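\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\newcommand{\D}{\mathscr D}
\newcommand{\DT}{\mathscr D_{\mathrm T}}
\newcommand{\De}{\mathscr D_{\mathrm e}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\da}{\mathbf a}
\newcommand{\db}{\mathbf b}
\newcommand{\dx}{\mathbf x}
\newcommand{\dz}{\mathbf z}
\newcommand{\leT}{\le_{\mathrm T}}
\newcommand{\lee}{\le_{\mathrm e}}
\newcommand{\restrict}{\upharpoonright}
\DeclareMathOperator{\ind}{ind}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{que}{Question}

\begin{document}
\title{No two cones of Turing degrees are isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose $\pi$ is an isomorphism from the Turing degrees above $\da$ onto the Turing degrees above $\db$.
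We prove that $\da=\db$ and that $\pi$ is the identity.
The same is true inside every jump ideal, and for the enumeration degrees.
Moreover, one parameter-free formula gives a biinterpretation of every cone of Turing degrees with second-order arithmetic.
Consequently a single sentence distinguishes the Turing degrees from all of their proper cones.
\end{abstract}
\tableofcontents
\newpage

\section{Introduction}

Write $\DT$ for the partial order of the Turing degrees and $\DT(\ge\da)$ for the \emph{cone} of degrees above $\da$.
Because constructions of degrees tend to relativize, Rogers \cite{Rogers} asked whether every cone is isomorphic to $\DT$.
This became known as the homogeneity problem. We answer it in the following sharp form.

\begin{que}\label{homog}
For which $\da$ and $\db$ are $\DT(\ge\da)$ and $\DT(\ge\db)$ isomorphic?
For which $\da$ is $\DT(\ge\da)$ elementarily equivalent to $\DT$?
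\end{que}

In 1970 Feiner \cite{Feiner} showed that not all cones are isomorphic if the jump is added to the language.
Shore showed that some cones are not isomorphic to $\DT$ as partial orders \cite{Shore79}, and then that some are not even elementarily equivalent to it \cite{Shore82}.
The coding methods behind these results have been developed extensively \cite{NS,SW,NSS,Shore07}.
They locate the base of a cone only up to its double jump at best.
To our knowledge it has remained open whether the cone above a nonzero low degree can be isomorphic to $\DT$.

The companion problem concerns automorphisms.
Slaman and Woodin proved that an automorphism of $\DT$ is induced by an arithmetic function on reals (see \cite{Slaman}).
Kjos-Hanssen \cite{KH18} ruled out nontrivial automorphisms coming from permutations of $\omega$.
The general case was settled this year.

\begin{thm}[OpenAI \cite{OAI}]\label{rigid}
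The only automorphism of $\DT$ is the identity.
\end{thm}

This does not answer Question \ref{homog}.
An isomorphism between two cones is not given as part of an automorphism of $\DT$, and the two bases, being the least elements, can only be told apart by what lies above them.

We show that every isomorphism between cones is an identity map (Theorem \ref{main}).
This remains true for cones in an arbitrary jump ideal, countable or not, and for cones of enumeration degrees with arbitrary bases (Theorem \ref{enum}).
It follows that an upward closed set of degrees is determined by its order type.
We then show that the identification of the degrees in a cone is first-order, uniformly in the cone (Theorem \ref{biint}).
So the answers to Question \ref{homog} are ``only $\da=\db$'' and ``only $\da=\mathbf 0$''.

The proof uses neither Theorem \ref{rigid} nor the Slaman--Woodin representation theorem.
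The place of the latter is taken by Theorem \ref{constant}, which is the main new ingredient.
It says that an arbitrary isomorphism is given by a single functional on many columns of a generic set, and it is proved by rearranging those columns.
We then recover the base of the cone by making it a coefficient of a linear form in two generics.

Several ideas are borrowed.
Decoding a real from the images of linear forms in generics comes from \cite{OAI} and Marks's exposition \cite{Marks}.
The halving step and the splitting bit in Section \ref{decoding} are adapted from the account of that argument in \cite{KH26}.
Lemma \ref{sequence} is an instance of the effective successor structures of \cite{NSS}; see \cite{GM} for such structures below generics.
Lemma \ref{coding} uses the method of Kleene and Post \cite{KP}, and the use of meets of generics goes back to Jockusch and Posner \cite{JP}.

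\section{Degrees and generics}

To treat both reducibilities at once, we regard Turing degrees as enumeration degrees.
Let $\Gamma_i$ be the enumeration operators and $\Phi_i$ the Turing functionals.
Let $\deg X$ be the enumeration degree of $X$, and $\De$ the set of these degrees.
Put $X^+=X\oplus(\omega\setminus X)$.
Then $X\leT Y$ iff $X^+\lee Y^+$, so we identify $\DT$ with the set of \emph{total} degrees $\deg X^+$.
The letter $\D$ stands for either $\DT$ or $\De$, the same one throughout a statement. We write
\[
\da[X]=\da\vee\deg X^+ .
\]
The $n$th column of $X$ is $X_n$, and $X+Y$ is the bitwise sum modulo $2$.

\begin{df}
An \emph{ideal above $\da$} is a nonempty subset of $\D(\ge\da)$ that is closed under joins and is downward closed in $\D(\ge\da)$.
A \emph{jump ideal} is a nonempty $M\subseteq2^\omega$ that is closed under $\oplus$ and the jump, and downward closed under $\leT$.
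If $\da\in\D$ has a member in $M$, then $\D^M(\ge\da)$ is the set of those degrees in $\D(\ge\da)$ that have a member in $M$.
\end{df}

A jump ideal is also downward closed under $\lee$.
Hence $\D^M(\ge\da)$ is an ideal above $\da$, and all members of its degrees lie in $M$.
Taking $M=2^\omega$ gives the whole cone.

\begin{df}
A set $G$ is \emph{generic over $Z$} if it is $2$-generic relative to $Z$.
That is, for each $\Sigma^0_2(Z)$ set $W$ of strings, some initial segment of $G$ either belongs to $W$ or has no extension in $W$.
\end{df}

We use the following standard facts freely; see \cite{Jockusch}, and \cite{Yu} for (iii).

\begin{lem}\label{generic}
\begin{enumerate}[(i)]
\item Each cylinder $[\sigma]$ contains some $G\leT Z''$ that is generic over $Z$.
No set generic over $Z$ is computable from $Z$.
\item If a $\Pi^0_2(Z)$ statement holds of a set $G$ generic over $Z$, then there is $\sigma\prec G$ such that it holds of all sets in $[\sigma]$ that are generic over $Z$.
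\item $G\oplus H$ is generic over $Z$ iff $G$ is generic over $Z$ and $H$ is generic over $G\oplus Z$.
Genericity over $Z$ is preserved by $Z$-computable homeomorphisms of $2^\omega$.
\item If $G$ is generic over $Z^{(k)}$, then $(G\oplus Z)^{(k)}\leT G\oplus Z^{(k)}$.
\end{enumerate}
\end{lem}

In particular, if $Q$ is generic over $Z$, then each column of $Q$ is generic over the join of $Z$ with the other columns.
Also, every cylinder contains infinitely many columns of $Q$.

\begin{lem}\label{meet}
If $U\lee V$ and $G$ is generic over $V$, then
\[
\deg(U\oplus G^+)\wedge\deg V=\deg U .
\]
\end{lem}
\begin{proof}
Suppose $Y\lee V$ and $Y=\Gamma_i(U\oplus G^+)$.
Both $U$ and $Y$ are c.e.\ in $V$, so ``$\Gamma_i(U\oplus G^+)\subseteq Y$'' is a $\Pi^0_2(V)$ statement about $G$.
It therefore holds of all generics in $[\sigma]$, for some $\sigma\prec G$.
Every extension of $\sigma$ extends to a generic, and so
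\[
Y=\bigcup_{\tau\succeq\sigma}\Gamma_i(U\oplus\tau^+).
\]
Here $\tau^+=\tau^{-1}(1)\oplus\tau^{-1}(0)$, a notation we use for all partial $\{0,1\}$-valued functions.
Hence $Y\lee U$.
\end{proof}

\section{Isomorphisms are arithmetically bounded}

In this section $\pi:\A\to\B$ is an isomorphism from an ideal above $\da$ onto an ideal above $\db$, and $A\in\da$.
Note that $\pi$ preserves joins and all existing meets.

\begin{lem}\label{sequence}
Let $D$ be generic over $A$, with $\da[D]\in\A$.
Let $E$ be a set with $\pi(\da[D])\le\deg E\in\B$.
Then there is a function $h\leT E^{(4)}$ such that
\[
\Gamma_{h(n)}(E)\in\pi(\da[D_n])\qquad\text{for all }n.
\]
\end{lem}
\begin{proof}
For $i\in\{0,1\}$ let
\[
S^i=\bigoplus_n D_{2n+i},\qquad T^i=\bigoplus_n\,(D_{2n+i}+D_{2n+i+1}).
\]
The map $D\mapsto S^{1-i}\oplus T^i$ is a computable homeomorphism, so $T^i$ is generic over $A\oplus S^{1-i}$.
If $n\equiv i\pmod 2$, then $D_n\oplus T^i\equiv_{\mathrm T}D_{n+1}\oplus T^i$, and Lemma \ref{meet} gives
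\begin{equation}\label{succ}
\da[D_{n+1}]=\bigl(\da[D_n]\vee\da[T^i]\bigr)\wedge\da[S^{1-i}].
\end{equation}
The images of these degrees satisfy the same equation in $\B$, and they all lie below $\deg E$.

The relation $\Gamma_i(E)\lee\Gamma_j(E)$ is $\Sigma^0_3(E)$.
So is the relation $\deg\Gamma_i(E)\in\B$: it says that the degree is above $\db$ and, if $\D=\DT$, that it contains some $\Gamma_j(E)$ of the form $X^+$.
Therefore ``$\deg\Gamma_k(E)$ is the meet in $\B$ of $\deg\Gamma_i(E)$ and $\deg\Gamma_j(E)$'' is $\Pi^0_4(E)$.
Indices for joins can be found computably.
Starting from indices for the images of $\da[D_0]$, $\da[S^i]$ and $\da[T^i]$, the oracle $E^{(4)}$ now computes $h$ by recursion along \eqref{succ}.
\end{proof}

\begin{lem}\label{coding}
Let $D$ be generic over $A$, and let $J=(A\oplus D)'$.
For every set $X$ there is a set $Z_X$ such that
\begin{enumerate}[(i)]
\item $Z_X\leT X\oplus J$ and $Z_X\lee X\oplus J^+$;
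\item if $n\in X$ then $D_n^+\lee Z_X$;
\item if $n\notin X$ then $D_n^+\not\lee A\oplus Z_X^+$.
\end{enumerate}
\end{lem}
\begin{proof}
We build, independently of $X$, a partial function $\sigma$ from $\omega\times\omega$ to $2$ whose domain meets each column in a finite set. We then put
\[
Z_X(k,m)=
\begin{cases}
\sigma(k,m)&\text{if this is defined},\\
X(k)\cdot D_k^+(m)&\text{otherwise}.
\end{cases}
\]
This ensures (ii).

At stage $s$, call $\tau$ \emph{permitted} if it extends the current finite approximation to $\sigma$ by finitely many points, all in columns $\ge s$.
For $I\subseteq\{0,\dots,s-1\}$, let $Z_{I,\tau}$ be the partial function that agrees with $\tau$ on its domain and equals $I(k)\cdot D_k^+(m)$ at the other points $(k,m)$ with $k<s$.
Consider in turn each such $I$, each $n<s$ with $n\notin I$, and each $i<s$.
If some permitted $\tau$ satisfies
\[
\Gamma_i(A\oplus Z_{I,\tau}^+)\not\subseteq D_n^+,
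\]
make the first one found the current approximation.
These questions are $\Sigma^0_1(A\oplus D)$, and column $k$ is not touched after stage $k$.
So $J$ computes $\sigma$ and its domain, which gives (i).

Suppose $n\notin X$ and $\Gamma_i(A\oplus Z_X^+)=D_n^+$.
Look at a stage $s>n,i$, at the step for $n$, $i$ and $I=X\cap\{0,\dots,s-1\}$.
No $\tau$ was found there, since $Z_X$ would extend $Z_{I,\tau}$.
So $D_n^+$ is the union of the sets $\Gamma_i(A\oplus Z_{I,\tau}^+)$ over the $\tau$ permitted at that step.
Then $D_n$ is computable from $A\oplus\bigoplus_{k\in I}D_k$, contrary to genericity.
\end{proof}

\begin{thm}\label{bound}
Let $D$ and $J$ be as in Lemma \ref{coding}. Suppose that $\da[J]\in\A$, and let $E\in\pi(\da[J])$.
If $\dx\in\A$, $X\in\dx$ and $Y\in\pi(\dx)$, then
\[
X\leT(Y\oplus E)^{(5)}.
\]
\end{thm}
\begin{proof}
All members of $\dx$ are c.e.\ in each other.
So it suffices to find one $X\in\dx$ that is computable from $(Y\oplus E)^{(4)}$.
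If $\D=\De$, take any $X\in\dx$ and let $\dz=\da\vee\deg Z_X$.
If $\D=\DT$, take $X\in\dx$ of the form $S^+$ and let $\dz=\da[Z_X]$.
In both cases Lemma \ref{coding} shows that $\dz\le\dx\vee\da[J]$, so that $\dz\in\A$, and that
\[
n\in X\iff\da[D_n]\le\dz .
\]
Let $W\in\pi(\dz)$. Then $W\lee Y\oplus E$.
With $h$ from Lemma \ref{sequence}, we have $n\in X$ iff $\Gamma_{h(n)}(E)\lee W$.
The relation $\Gamma_i(E)\lee W$ is $\Sigma^0_3(Y\oplus E)$, and $h\leT E^{(4)}$.
\end{proof}

\begin{cor}\label{same}
Suppose $\A=\D^M(\ge\da)$ and $\B=\D^N(\ge\db)$ for jump ideals $M$ and $N$.
Then $M=N$, and there is $C\in M$ with $A\leT C$ such that
\[
Y\leT(X\oplus C)^{(5)}\qquad\text{whenever }X\in\dx\in\A\text{ and }Y\in\pi(\dx).
\]
\end{cor}
\begin{proof}
We can choose $D$, and hence $J$, in $M$.
Every set in $M$ is computable from a member of a degree in $\A$, so $M\subseteq N$ by Theorem \ref{bound}.
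Applying the theorem to $\pi^{-1}$ gives $N\subseteq M$ and the displayed bound.
\end{proof}

\section{Indices are locally constant}

In this section and the next we fix a jump ideal $M$, an isomorphism
\[
\pi:\D^M(\ge\da)\to\D^M(\ge\db),
\]
and sets $A$ and $C$ as in Corollary \ref{same}. Let $P=C^{(9)}$.

If $G\in M$ is generic over $P$, then the members of $\pi(\da[G])$ are computable from $(G\oplus C)^{(5)}$, and hence from $G\oplus C^{(5)}$.
This justifies the following definition.

\begin{df}
For $G\in M$ generic over $P$, let $\ind(G)$ be the least $e$ such that $\Phi_e(G\oplus C^{(5)})$ is the characteristic function of a member of $\pi(\da[G])$.
\end{df}

We have no regularity assumption on $\pi$, so at the outset nothing is known about the function $\ind$.
Along the columns of a single generic, however, it can be computed.

\begin{lem}\label{index}
If $Q\in M$ is generic over $P$, then the function $n\mapsto\ind(Q_n)$ is computable from $Q\oplus P$.
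\end{lem}
\begin{proof}
Let $E\in\pi(\da[Q])$, so that $E\leT(Q\oplus C)^{(5)}$.
Lemma \ref{sequence} gives $h\leT(Q\oplus C)^{(9)}$ with $\Gamma_{h(n)}(E)\in\pi(\da[Q_n])$.
The relation
\[
\text{``$\Phi_e(Q_n\oplus C^{(5)})$ is a set of the same degree as $\Gamma_i(E)$''}
\]
is $\Sigma^0_3$ relative to $(Q\oplus C)^{(5)}$.
So our function is computable from $(Q\oplus C)^{(9)}$, which is computable from $Q\oplus P$.
\end{proof}

The number $\ind(Q_n)$ depends only on the set $Q_n$, and not on its position in $Q$.
So Lemma \ref{index} constrains the same numbers again each time we rearrange columns of $Q$ into a new generic.

\begin{thm}\label{constant}
If $Q\in M$ is generic over $P$, then there are a number $e$ and a string $\alpha$ such that $\ind(Q_n)=e$ whenever $Q_n\in[\alpha]$.
\end{thm}
\begin{proof}
Suppose not.
Finitely many exceptions could be removed by lengthening $\alpha$, so
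\begin{equation}\label{many}
\text{for all $e$ and $\alpha$, infinitely many $Q_n\in[\alpha]$ have $\ind(Q_n)\ne e$.}
\end{equation}
We build an injection $s:\omega\to\omega$ by finite extensions, so that
\[
Q^*=\bigoplus_m Q_{s(m)}
\]
is generic over $P$ but $Q^*\oplus P$ does not compute $m\mapsto\ind(Q_{s(m)})$.

Suppose $s(0),\dots,s(m-1)$ have been chosen, where $m\ge1$.
Say that a string $\tau$ \emph{fits} if, for each $k<m$, its $k$th column agrees with $Q_{s(k)}$.
Every initial segment of the eventual $Q^*$ fits.
Conversely, if $\tau$ fits, then we can extend $s$ so as to guarantee $\tau\prec Q^*$, because every cylinder contains infinitely many columns of $Q$.
We alternate between steps of the following two kinds.

\emph{Step for a $\Sigma^0_2(P)$ set $W$ of strings.}
If some $\tau\in W$ fits, guarantee $\tau\prec Q^*$.
Otherwise consider $Q_{s(0)}\oplus\dots\oplus Q_{s(m-1)}$, which is generic over $P$.
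It does not meet the $\Sigma^0_2(P)$ set of strings that extend the first $m$ columns of some member of $W$.
So one of its initial segments is incompatible with the first $m$ columns of every member of $W$.
Then every long enough initial segment of $Q^*$ has no extension in $W$, and there is nothing to do.

\emph{Step for a functional $\Phi_i$.}
Ask whether $\Phi_i(\tau\oplus P;m)$ converges for some $\tau$ that fits.
If not, $\Phi_i(Q^*\oplus P)$ will be partial.
If so, let $e$ be the value, and let $\alpha$ be a string extending the $m$th column of $\tau$.
By \eqref{many} there is an unused $n$ with $Q_n\in[\alpha]$ and $\ind(Q_n)\ne e$.
Put $s(m)=n$. The string $\tau$ still fits, so we can guarantee $\tau\prec Q^*$. Then
\[
\Phi_i(Q^*\oplus P;m)=e\ne\ind(Q_{s(m)}).
\]

Infinitely many steps extend $s$, so $s$ is total.
By Lemma \ref{index} for $Q$, the construction is computable from $(Q\oplus P)''$.
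Thus $Q^*\in M$, and this contradicts Lemma \ref{index} for $Q^*$.
\end{proof}

\section{Images of generics compute the base}\label{decoding}

Identify $X\in2^\omega$ with the power series $\sum_nX(n)\xi^n$ in the ring $R=\mathbb F_2[[\xi]]$.
Addition is the operation $+$ already in use, and multiplication is computable.
The ideal $\xi^\ell R$ consists of the sequences that begin with $\ell$ zeros.

\begin{thm}\label{decode}
Suppose $\deg t^+\le\da$. If $Q\in M$ is generic over $P$, then
\[
\deg t^+\le\pi(\da[Q]).
\]
\end{thm}
\begin{proof}
Note that $t\leT A\leT P$.
Fix $Y\in\pi(\da[Q])$, and let $e$ and $\alpha$ be given by Theorem \ref{constant}.
Put $F(X)=\Phi_e(X\oplus C^{(5)})$. Thus
\begin{equation}\label{correct}
F(Q_n)\in\pi(\da[Q_n])\ \text{ and so }\ F(Q_n)\lee Y,\qquad\text{whenever }Q_n\in[\alpha].
\end{equation}

\emph{Step 1: five equations.}
Choose two different columns $G$ and $H$ of $Q$, with $G\in[\alpha]$.
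For $r\in\{1,\xi,t\}$ the map $(G,H)\mapsto(G+rH,H)$ is a $P$-computable homeomorphism, so $G+rH$ is generic over $P$.
Hence there are partial $P$-computable functionals $K$ and $L_r$ with
\[
K(H)\in\pi(\da[H]),\qquad L_r(G+rH)\in\pi(\da[G+rH]).
\]
Since $\deg t^+\le\da$, we have $\da[G+rH]\le\da[Q]$.
So the sets $K(H)$ and $L_r(G+rH)$ are all enumeration reducible to $Y$. We also have
\begin{align*}
\da[G+H]&\le\da[G]\vee\da[H],\\
\da[H]&\le\da[G]\vee\da[G+rH]&&(r=1,\xi),\\
\da[G]&\le\da[H]\vee\da[G+rH]&&(r=1,t).
\end{align*}
Applying $\pi$, we obtain enumeration operators $\Lambda$, $\Delta_r$, $\Theta_r$ such that the following hold at $(x,y)=(G,H)$:
\begin{align}
L_1(x+y)&=\Lambda\bigl(F(x)\oplus K(y)\bigr),\label{eqL}\\
K(y)&=\Delta_r\bigl(F(x)\oplus L_r(x+ry)\bigr)&&(r=1,\xi),\label{eqK}\\
F(x)&=\Theta_r\bigl(K(y)\oplus L_r(x+ry)\bigr)&&(r=1,t).\label{eqF}
\end{align}
The assertion that all these terms are defined and the equations hold is $\Pi^0_2(P)$.
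So there is $\ell\ge|\alpha|$ such that it holds at every pair $(G+v,H+w)$ that is generic over $P$ and has $v,w\in\xi^\ell R$.
We do not need the functionals to represent $\pi$ at these other pairs.

\emph{Step 2: calculating with names.}
Let $U$ be the join of the sets $Q_n+G$, over the columns $Q_n$ other than $G$ and $H$, and let
\[
V=\{v\in\xi^\ell R: v\leT U\oplus P\}.
\]
This set is closed under addition and under multiplication by $P$-computable elements of $R$.
The map $Q\mapsto(U,G,H)$ is a computable homeomorphism, so $(G,H)$ is generic over $U\oplus P$.
The same is then true of $(G+v,H+w)$ for $v,w\in V$.
Thus \eqref{eqL}--\eqref{eqF} hold at all these pairs.

For $v\in V$ call $\langle v\rangle=F(G+v)$ the \emph{name} of $v$.
We claim that each of the operations
\begin{equation}\label{ops}
\langle v\rangle\mapsto\langle tv\rangle,\qquad
\langle\xi v\rangle\mapsto\langle v\rangle,\qquad
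\langle v\rangle\oplus\langle w\rangle\mapsto\langle v+w\rangle
\end{equation}
is performed, for all $v,w\in V$, by a single enumeration operator with $Y$ as an additional argument.

Equations \eqref{eqK} and \eqref{eqF} at $(G+v,H+v)$, with $r=1$, read
\[
K(H+v)=\Delta_1\bigl(\langle v\rangle\oplus L_1(G+H)\bigr),\qquad
\langle v\rangle=\Theta_1\bigl(K(H+v)\oplus L_1(G+H)\bigr).
\]
So with the help of $Y$ we may pass uniformly between $\langle v\rangle$ and $K(H+v)$.
Next, \eqref{eqF} at $(G+tv,H+v)$ and \eqref{eqK} at $(G+\xi v,H+v)$ give
\begin{align*}
\langle tv\rangle&=\Theta_t\bigl(K(H+v)\oplus L_t(G+tH)\bigr),\\
K(H+v)&=\Delta_\xi\bigl(\langle\xi v\rangle\oplus L_\xi(G+\xi H)\bigr).
\end{align*}
Finally, \eqref{eqL} at $(G+v,H+w)$ and \eqref{eqF} at $(G+v+w,H)$ give
\[
\langle v+w\rangle=\Theta_1\Bigl(K(H)\oplus\Lambda\bigl(\langle v\rangle\oplus K(H+w)\bigr)\Bigr).
\]
This proves the claim.

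\emph{Step 3: reading a digit from a name.}
Take two different columns $X$ and $\widetilde X$ of $Q$ in $[G\restrict\ell]$.
Then $\da[X]\ne\da[\widetilde X]$, so $F(X)\ne F(\widetilde X)$ by \eqref{correct}.
We may assume that there is $j\in F(\widetilde X)\setminus F(X)$.

Call a string \emph{negative} if it has no extension $\tau$ for which the computation $F(\tau;j)$ converges with value $1$.
Some initial segment of $X$ is negative, whereas $G\restrict\ell$ is not.
Let $\sigma i$ be the shortest negative initial segment of $X$, where $i\in\{0,1\}$, and put $m=|\sigma|$. Then $m\ge\ell$.
As $\sigma$ is not negative, there is a proper extension $\beta$ of $\sigma$ with $F(\beta;j)=1$.

For each of the finitely many strings $\rho\succ\sigma$ of length $|\beta|$, choose a column $X^\rho\in[\rho]$ of $Q$ other than $G$ and $H$.
Put $u_\rho=X^\rho+G$.
Then $u_\rho\in V$, and $\langle u_\rho\rangle=F(X^\rho)\lee Y$ by \eqref{correct}.

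Let $v\in V\cap\xi^mR$. For each $\rho$ we have
\[
\langle v+u_\rho\rangle=F(X^\rho+v),\qquad X^\rho+v\in[\sigma].
\]
For one $\rho$ we have $X^\rho+v\in[\beta]$, and hence $j\in\langle v+u_\rho\rangle$.
On the other hand, whenever $j\in\langle v+u_\rho\rangle$ we have $X^\rho+v\notin[\sigma i]$, which means that
\[
v(m)=\rho(m)+i+1\pmod 2 .
\]
We can therefore search for a $\rho$ with $j\in\langle v+u_\rho\rangle$ and output this bit.
By \eqref{ops}, this gives an enumeration operator $\Xi$ such that
\begin{equation}\label{read}
\Xi(\langle v\rangle\oplus Y)=\{v(m)\}\qquad\text{for all }v\in V\cap\xi^mR.
\end{equation}

\emph{Step 4: reading $t$.}
Choose $\rho$ and $\rho'$ as above with $\rho(m)\ne\rho'(m)$, and let $u=u_\rho+u_{\rho'}$.
Then $u\in V\cap\xi^mR$, $u(m)=1$ and $\langle u\rangle\lee Y$. Put
\[
v_n=u\sum_kt(n+k)\xi^k\ \in\ V\cap\xi^mR .
\]
We have
\[
v_0=tu,\qquad v_n(m)=t(n),\qquad \xi v_{n+1}=v_n+t(n)u .
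\]
Composing the operations \eqref{ops} according to these equations, we find, effectively in a string $\eta$, an enumeration operator $\Psi_\eta$ such that $\Psi_\eta(Y)=\langle v_n\rangle$ if $\eta=t\restrict n$.

Accept the empty string, and accept $\eta c$ once $\eta$ has been accepted and $c$ has appeared in $\Xi(\Psi_\eta(Y)\oplus Y)$.
The set of accepted strings is enumeration reducible to $Y$.
By \eqref{read} and induction on length, it is the set of initial segments of $t$.
Hence $t^+\lee Y$.
\end{proof}

\begin{cor}\label{total}
Every total degree below $\da$ is below $\db$.
\end{cor}
\begin{proof}
Let $\deg t^+\le\da$.
Choose $Q\in M$ generic over $P$, and $\widetilde Q\in M$ generic over $Q\oplus P$.
By Lemma \ref{meet}, $\da[Q]\wedge\da[\widetilde Q]=\da$.
The degree $\db[t]$ is in the range of $\pi$, and by Theorem \ref{decode} it is below both $\pi(\da[Q])$ and $\pi(\da[\widetilde Q])$.
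So $\db[t]=\pi(\da)=\db$.
\end{proof}

\section{Main result}

\begin{thm}\label{main}
Let $M$ and $N$ be jump ideals, and let
\[
\pi:\DT^M(\ge\da)\to\DT^N(\ge\db)
\]
be an order isomorphism. Then $M=N$, $\da=\db$, and $\pi$ is the identity.
In particular, every cone of Turing degrees is rigid, and distinct cones are not isomorphic.
\end{thm}
\begin{proof}
By Corollary \ref{same}, $M=N$.
For $\dx$ in the domain, $\pi$ restricts to an isomorphism from $\DT^M(\ge\dx)$ onto $\DT^M(\ge\pi(\dx))$.
Corollary \ref{total}, applied to this restriction, gives $\dx\le\pi(\dx)$.
Applied to its inverse, it gives $\pi(\dx)\le\dx$.
\end{proof}

\begin{cor}\label{upset}
Every order isomorphism between upward closed sets of Turing degrees is an identity map.
\end{cor}
\begin{proof}
It maps the cone above each $\dx$ in its domain onto the cone above the image of $\dx$.
\end{proof}

For example, the PA degrees form a rigid partial order, and no other upward closed set of degrees is isomorphic to it.
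Likewise a Muchnik degree is determined by the order type of the set of Turing degrees that compute a solution.

\section{Defining the base}

We turn to the second half of Question \ref{homog}.
Here it is convenient to write $\deg_{\mathrm T}X$ for $\deg X^+$.

\begin{df}
A \emph{patch} from $\DT(\ge\da)$ to $\DT(\ge\db)$ is an isomorphism from a countable ideal above $\da$ onto a countable ideal above $\db$.
It \emph{covers} a pair of degrees $(\mathbf u,\mathbf v)$, where $\mathbf u\ge\da$ and $\mathbf v\ge\db$, if $\mathbf u$ is in its domain and $\mathbf v$ is in its range.
A patch is \emph{persistent} if every such pair is covered by some patch extending it.
The two cones are \emph{locally isomorphic} if every such pair is covered by a persistent patch.
\end{df}

The notion of persistence is modeled on that of Slaman and Woodin \cite{Slaman}.

\begin{lem}\label{local}
$\DT(\ge\da)$ and $\DT(\ge\db)$ are locally isomorphic iff $\da=\db$.
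\end{lem}
\begin{proof}
If $\da=\db$, use restrictions of the identity.
Conversely, suppose the cones are locally isomorphic.
Take $A\in\da$ and $B\in\db$, and let $D$ be generic over $A\oplus B$.
Let $\rho$ be a persistent patch covering
\[
\mathbf u=\da[(A\oplus D)'],\qquad\mathbf v=\db[(B\oplus D)'].
\]
Choose $E\in\rho(\mathbf u)$ and $\widetilde E\in\rho^{-1}(\mathbf v)$.
Let $M$ consist of the sets arithmetic in $A\oplus B\oplus E\oplus\widetilde E$.
Since $M$ is countable, $\rho$ extends to a patch $\pi$ whose domain contains $\DT^M(\ge\da)$ and whose range contains $\DT^M(\ge\db)$.
By Theorem \ref{bound}, applied to $\pi$ with $E$ and to $\pi^{-1}$ with $\widetilde E$, the map $\pi$ takes the first of these sets onto the second.
So $\da=\db$ by Theorem \ref{main}.
\end{proof}

To express this criterion we use the following coding theorem.
It is stated in \cite{SW} for $\da=\mathbf 0$; we use its usual relativization (see also \cite[Section V.7]{Odifreddi}).

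\begin{thm}[Slaman and Woodin \cite{SW}]\label{SW}
For each $n$ there is a formula $\theta_n(x_1,\dots,x_n,\bar y)$ in the language $\{\le\}$ with the following property.
For every $\da$, each countable $n$-ary relation on $\DT(\ge\da)$ is defined in $\DT(\ge\da)$ by $\theta_n(\bar x,\bar{\mathbf p})$ for some parameters $\bar{\mathbf p}$.
\end{thm}

By adding a parameter as an upper bound, we may assume that every instance of $\theta_n$ defines a countable relation.
So first-order formulas can quantify over countable relations, in the same way in every cone.

A \emph{code} is a tuple of parameters defining a countable set of degrees, an ordering of that set of type $\omega$, and a subset $S$ of it.
It codes the set of those $n$ for which the $n$th element lies in $S$.
Every set has a code in every cone.
Being a code is first-order, since well-foundedness can be tested on countable subsets.
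Addition and multiplication on a code, and the order isomorphism between two codes, are uniquely determined countable relations.
Hence each statement of second-order arithmetic about coded sets has a translation into the language $\{\le\}$ that does not depend on the cone.

\begin{thm}\label{biint}
There is a formula $\varphi(x,\bar y)$ in the language $\{\le\}$, with no parameters, such that for all $\da$ and all $\dx,\bar{\mathbf p}$ in $\DT(\ge\da)$,
\[
\DT(\ge\da)\models\varphi(\dx,\bar{\mathbf p})\iff
\bar{\mathbf p}\text{ codes a set $X$ with }\deg_{\mathrm T}X=\dx .
\]
\end{thm}
\begin{proof}
Let $\varphi$ say that $\bar{\mathbf p}$ codes a set $X$ such that $\DT(\ge\dx)$ and $\DT(\ge\deg_{\mathrm T}X)$ are locally isomorphic.
This is correct by Lemma \ref{local}. We check that it can be expressed.

The first cone is a definable subset of our structure.
The second is described in second-order arithmetic from $X$, so we can quantify over its elements by means of codes.
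A patch is specified by a code for a set $Y$ together with a countable relation that assigns a degree $\dz_n\ge\dx$ to the $n$th element of the code.
The patch is $\dz_n\mapsto\deg_{\mathrm T}Y_n$.
The requirements are that the $\dz_n$ form an ideal above $\dx$, that the degrees of the $Y_n$ form an ideal above $\deg_{\mathrm T}X$, and that $\dz_n\le\dz_k$ iff $Y_n\leT Y_k$.
These are first-order.
So are the statements that a patch covers a given pair and that one patch extends another.
\end{proof}

\begin{cor}
\begin{enumerate}[(i)]
\item There is a sentence that holds in $\DT(\ge\da)$ iff $\da=\mathbf 0$.
\item $\DT(\ge\da)$ and $\DT(\ge\db)$ are elementarily equivalent iff $\da$ and $\db$ belong to the same sets of degrees that are definable without parameters in second-order arithmetic.
\item If $j:\DT(\ge\da)\to\DT(\ge\db)$ is an elementary embedding, then $\da=\db$ and $j$ is the identity.
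\end{enumerate}
\end{cor}
\begin{proof}
Given a formula $\psi$ of second-order arithmetic, Theorem \ref{biint} provides a sentence saying that the least element of the cone is the degree of a set satisfying $\psi$.
Taking $\psi$ to express computability gives (i).
Arbitrary $\psi$ give one direction of (ii).
For the other, note that the set of bases of cones satisfying a given sentence is definable in second-order arithmetic.

For (iii), let $\bar{\mathbf p}$ code a set $X$ of degree $\dx$.
For each $n$, the statement that $n$ belongs to the coded set is first-order.
So $j(\bar{\mathbf p})$ also codes $X$.
Since $j$ preserves $\varphi$, we get $j(\dx)=\dx$. Finally $\db=j(\da)=\da$.
\end{proof}

\section{Cones of enumeration degrees}

The rigidity of $\De$ follows from Theorem \ref{rigid}, the definability of the total degrees \cite{CGLMS}, and Selman's theorem.
For cones we can dispense with the definability of totality.
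We need Selman's theorem inside a jump ideal, so we recall its proof.

\begin{lem}[Selman \cite{Selman}]\label{selman}
If $Y\not\lee X$, then there is $Z\leT(X\oplus Y)'$ such that $X\lee Z^+$ and $Y\not\lee Z^+$.
\end{lem}
\begin{proof}
We may assume that $X\ne\emptyset$.
Build a function $f$ from $\omega$ onto $X$ by finite extensions, using the oracle $(X\oplus Y)'$.
At stage $i$, if possible, extend by values in $X$ so that $\Gamma_i$, applied to the graph built so far, enumerates a number outside $Y$.
Then append an element of $X$, choosing $i$ if $i\in X$.
Let $Z$ be the graph of $f$, so that $X\lee Z\equiv_{\mathrm e}Z^+$.
If $Y=\Gamma_i(Z)$, then no extension was found at stage $i$.
In that case $Y$ is the set of all numbers enumerated by the extensions considered at that stage, and so $Y\lee X$.
\end{proof}

\begin{thm}\label{enum}
Theorem \ref{main} and Corollary \ref{upset} hold with $\De$ in place of $\DT$.
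\end{thm}
\begin{proof}
Let $\pi:\De^M(\ge\da)\to\De^N(\ge\db)$ be an isomorphism.
Again $M=N$, and all degrees in this proof are degrees of sets in $M$.
Corollary \ref{total}, applied to restrictions of $\pi$, shows that $\dx\le\pi(\dx)$ for all total $\dx\ge\da$.
Likewise $\dx\le\pi^{-1}(\dx)$ for all total $\dx\ge\db$.
So $\pi$ fixes every total degree above $\da\vee\db$.

Let $\dx\ge\da$ be total.
Every total $\dz\ge\dx\vee\db$ satisfies $\pi(\dx\vee\db)\le\pi(\dz)=\dz$.
By Lemma \ref{selman},
\[
\pi(\dx\vee\db)\le\dx\vee\db\le\pi(\dx),
\]
and therefore $\db\le\dx$.
As this holds for all total $\dx\ge\da$, Lemma \ref{selman} gives $\db\le\da$.
By symmetry $\da=\db$.

Applying this conclusion to the cones above $\mathbf y$ and $\pi(\mathbf y)$ shows that $\pi(\mathbf y)=\mathbf y$ for every $\mathbf y$ in the domain.
The statement about upward closed sets follows as before.
\end{proof}

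\newpage
\end{document}
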